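\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bR}{\mathbb R}
\newcommand{\bC}{\mathbb C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fe}{\mathfrak e}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\LB}{\mathrm{(LB)}}
\newcommand{\IH}{\mathrm{(IH)}}

\begin{document}
\title[Parabolic systems in one space dimension]{Failure of Gaussian estimates, blow-up, and nonuniqueness for parabolic systems in one space dimension}
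\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the theorems of Nash and Aronson fail for uniformly parabolic systems in divergence form already in one space dimension.
For every $\gamma\in(0,1/2)$ we construct a linear system of two equations with real symmetric coefficients, and also a single complex equation, with a solution that is smooth for $t<0$ and equals $\abs{x}^{-\gamma}$ at $t=0$. This range of $\gamma$ is optimal. For a generic complex coefficient, the solution with a given smooth datum of nonzero mean is unbounded on every open set.
We also construct a quasilinear system $u_t=(A(u)u_x)_x$ of two equations, with $A$ smooth, symmetric, and uniformly positive, for which a bounded smooth solution becomes discontinuous in finite time and then continues in two different ways.
Thus global regularity and uniqueness of bounded weak solutions both fail in every dimension, as soon as there are two equations.
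\end{abstract}
\maketitle

\section{Introduction}

The theory of scalar parabolic equations in divergence form rests on two results that ask nothing of the real coefficients beyond boundedness and ellipticity.
In 1958, Nash \cite{Nash} proved that weak solutions are H\"older continuous; the elliptic case is due independently to De Giorgi \cite{DG57}.
In 1967, Aronson \cite{Aronson} showed that the fundamental solution lies between two Gaussians.

For systems, and in particular for equations with complex coefficients, Gaussian upper bounds have been obtained under additional hypotheses; see \cite{Auscher, AMcT, CDK08, HK, Kim}.
Cho, Dong, and Kim \cite{CDK} isolated two such hypotheses, an interior H\"older estimate $\IH$ and a local boundedness estimate $\LB$. They proved that, given $\IH$, a Gaussian bound for the Green's matrix in a cylinder is equivalent to $\LB$.
One would like to know in which space dimensions $n$ these hypotheses hold automatically.
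For coefficients independent of time, $\IH$ holds when $n\le2$ \cite{AMcT, Kim} and can fail when $n\ge3$ \cite{DG68, Frehse}.
For coefficients that depend on time, singularities can form from smooth data. This was shown for $n\geq 3$ by Star\'a, John, and Mal\'y \cite{SJM, SJ} and by Frehse and Meinel \cite{FM}, and for $n=2$ by Mooney \cite{Mooney17, Mooney21}.
To our knowledge, the case $n=1$ has remained undecided.

In this article, we settle that case. We consider the systems
\begin{equation}\label{eq:lin}
u_t=\bigl(A(t,x)u_x\bigr)_x
\end{equation}
and
\begin{equation}\label{eq:ql}
u_t=\bigl(A(u)u_x\bigr)_x,
\end{equation}
where $x\in\bR$, $u$ takes values in $\bR^m$, and the $m\times m$ matrix $A$ satisfies
\begin{equation}\label{eq:ell}
A\xi\cdot\xi\ge\nu\abs{\xi}^2,\qquad \abs{A\xi}\le\nu^{-1}\abs{\xi},\qquad\forall\xi\in\bR^m,
\end{equation}
for some $\nu>0$.
There are reasons to expect regularity here. The energy inequality alone makes a solution H\"older continuous in $x$ at almost every time. Moreover, the known counterexamples draw their dissipation from the angular dependence of the solution, and a line has no angular variable.

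Nevertheless, we prove that for $m=2$ solutions of \eqref{eq:lin} can be as singular as the energy inequality permits, and that the Gaussian estimate
\begin{equation}\label{eq:gauss}
\abs{\cG(t,x,s,\xi)}\le \frac{C}{(t-s)^{1/2}}\exp\Bigl\{-\frac{\kappa\abs{x-\xi}^2}{t-s}\Bigr\},\qquad 0<t-s<T,
\end{equation}
for the Green's matrix is false. This happens even if $A$ is symmetric and is, at each point, as close as we please in relative terms to a multiple of the identity.

Our main result concerns \eqref{eq:ql}, which is the general form of a cross-diffusion system. Classical solutions of such systems persist as long as suitable H\"older bounds hold \cite{Amann}. Weak solutions are often available from an entropy inequality, but their regularity and uniqueness are known only in special cases; see \cite{Jungel}.
We exhibit a smooth symmetric $2\times2$ matrix $A(u)$ satisfying \eqref{eq:ell} and a bounded smooth initial datum for which the solution stays bounded, becomes discontinuous at one point, and afterwards has two different continuations. Both are smooth away from that point.
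The earlier quasilinear examples of blow-up have $n\geq3$ \cite{SJM, SJ}, or $n=2$ and $m=4$ \cite{Mooney17}. The present one has the smallest possible $n$ and $m$, and it therefore covers all $n\ge1$ and $m\ge2$.

The method is elementary. We identify $\bR^2$ with $\bC$ and look for self-similar solutions with a complex scalar coefficient. A Riccati substitution turns the profile into a curve in $\bC$ that must lead from $1$ to a point $b$ determined by the homogeneity. Before the singular time, parabolicity allows the curve to follow a fixed drift, and to move arbitrarily fast in any direction that increases its distance from $b$. The drift enters $b$ from the side facing away from $1$. A real coefficient cannot take the curve to that side, but a complex one can take it \emph{around} $b$. In the original variables, this detour is a thin moving layer across which the flux reverses its sign.

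The paper is arranged as follows. Section~\ref{sec:nd} fixes the notation. The main theorems are stated in Section~\ref{sec:main}, and their consequences are drawn in Section~\ref{sec:app}. Section~\ref{sec:p} contains the proofs. Three routine lemmas are deferred to the Appendix.

We close with some remarks on the sources of the ideas.
Prescribing a solution and then reading off the coefficients is the classical way to build counterexamples for systems \cite{DG68, Soucek}. Self-similar solutions of parabolic systems were used for this purpose in \cite{SJ}, and spiraling complex ones in \cite{FM, Mooney21}.
Obtaining nonuniqueness from two expanding self-similar solutions with the same homogeneous datum is an idea familiar from geometric flows and fluid mechanics \cite{AIC, GGM, JS}.
Nonuniqueness for quasiconvex and polyconvex gradient flows in dimensions $n\geq 2$ has been obtained by convex integration \cite{MRS, GKY}; those systems do not satisfy the strong parabolicity condition.

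\section{Notation and Definitions}\label{sec:nd}

\subsection{Weak solutions}
A weak solution of \eqref{eq:lin} or \eqref{eq:ql} is a function $u$ that is continuous in $t$ with values in $L^2_{loc}$, has $u_x$ locally square integrable in $(t,x)$, and satisfies the system in the sense of distributions; see \cite{LSU}.
If $A(t,x)$ is smooth with bounded derivatives on a time interval, then on that interval \eqref{eq:lin} has a classical Green's matrix $\cG(t,x,s,\xi)$, on the line or on an interval with Dirichlet conditions; see \cite{Eidelman}. We use Green's matrices only in this situation.
Of the conditions $\IH$ and $\LB$ in \cite{CDK}, we need only the fact that each of them forces weak solutions to be locally bounded in the interior.

We recall that a smooth even function of $y\in\bR$ is a smooth function of $y^2\in[0,\infty)$. Complex powers of positive numbers are defined with the real logarithm.

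\subsection{Complex equations and symmetric systems}\label{sec:sym}
With $\bR^2=\bC$, the equation
\begin{equation}\label{eq:cx}
u_t=\bigl(a(t,x)u_x\bigr)_x
\end{equation}
is a system of the form \eqref{eq:lin}. It satisfies \eqref{eq:ell} if $a$ takes values in a compact subset of $\{\Re z>0\}$.

A given solution of \eqref{eq:cx} also solves a real symmetric system. For $a=\alpha+i\beta$ with $\alpha>0$ and a unit vector $e\in\bC$, let $S(a,e)$ be the real linear map whose matrix in the basis $(e,ie)$ is
\[
\begin{pmatrix}\alpha&\beta\\ \beta&\alpha+\beta^2/\alpha\end{pmatrix}.
\]
It is symmetric, positive definite, and smooth in $(a,e)$. With $\tau=\abs{\beta}/\alpha$, we have
\begin{equation}\label{eq:S}
S(a,e)e=ae,\qquad S(1,e)=I,\qquad \norm{S(a,e)-\alpha I}\le(\tau+\tau^2)\alpha .
\end{equation}
In particular, $S(a,e)u_x=au_x$ whenever $u_x$ is a real multiple of $e$.

\section{Main results}\label{sec:main}

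The first theorem provides singular solutions of linear systems.

\begin{theorem}\label{thm1}
Let $0<\theta<\pi/2$ and $0<\gamma<(1+e^{\pi\cot\theta})^{-1}$.
There are smooth, even, nowhere vanishing functions $a_0,U:\bR\to\bC$, with $\abs{\arg a_0}<\theta$ everywhere and $a_0(y)=1$ for large $\abs y$, such that the following holds. Set $a(t,x)=a_0(x/\sqrt{-t})$ for $t<0$ and $a(t,x)=1$ for $t\ge0$.
\begin{enumerate}[(a)]
\item
The function $u(t,x)=\abs{t}^{-\gamma/2}U(x/\sqrt{\abs t})$, $t<0$, extends to a weak solution of \eqref{eq:cx} in $\bR\times\bR$. It is smooth except at the origin, and
\[
u(0,x)=\abs{x}^{-\gamma}.
\]
\item
The same function solves \eqref{eq:lin} with $A(t,x)=A_0(x/\sqrt{-t})$ for $t<0$ and $A(t,x)=I$ for $t\geq0$. Here $A_0$ is a smooth, even, symmetric, positive definite $2\times2$ matrix function that equals $I$ for large $\abs y$, and
\[
\norm{A_0-(\Re a_0)I}\le(\tan\theta+\tan^2\theta)\Re a_0 .
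\]
\item
Let $\cG$ be the Green's function of \eqref{eq:cx} on the line. For every pole $(s,\xi)$ with $s<0$ and every $p\in[1,\infty]$, there is $c>0$ such that
\[
\norm{\cG(t,\cdot,s,\xi)}_{L^p(\bR)}\ge c\,\abs{t}^{(1/p-\gamma)/2},\qquad s<t<0 .
\]
\end{enumerate}
\end{theorem}

\begin{remark}
Letting $\theta\to\pi/2$, we obtain every $\gamma\in(0,1/2)$. No larger $\gamma$ is possible, because a weak solution belongs to $L^2_{loc}$ at each time.
\end{remark}

The next theorem says that singularities of this kind are typical. Let $\cK$ be a compact subset of $\{\Re z>0\}$ containing the range of one of the functions $a_0$ in Theorem~\ref{thm1}. Let $\cX$ be the set of measurable maps $a:(0,\infty)\times\bR\to\cK$, with the complete metric
\[
d(a,\tilde a)=\int_0^\infty\!\!\int_\bR\abs{a-\tilde a}\,e^{-t-\abs x}\,dx\,dt .
\]

\begin{theorem}\label{thm2}
Let $g\in C_c^\infty(\bR)$ with $\int g\ne0$. For all $a$ in a dense $G_\delta$ subset of $\cX$, the finite energy solution of \eqref{eq:cx} with $u(0,\cdot)=g$ is essentially unbounded on every nonempty open subset of $(0,\infty)\times\bR$.
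\end{theorem}

By \S\ref{sec:sym}, these nowhere continuous functions also solve real symmetric $2\times2$ systems with measurable coefficients.

We now turn to quasilinear systems.

\begin{theorem}\label{thm3}
There is a smooth map $A$ from $\bR^2$ to the symmetric positive definite $2\times2$ matrices, equal to $I$ outside a compact set, such that \eqref{eq:ql} has two bounded weak solutions $u^{(1)},u^{(2)}$ in $\bR\times\bR$ with the following properties.
\begin{enumerate}[i)]
\item Both solutions are smooth except at the origin.
\item For $t<0$, both are equal to $\abs{t}^{-i/2}U_-(x/\sqrt{\abs t})$. The profile $U_-$ is smooth and even, and all its derivatives are bounded. Its modulus has a strictly negative derivative with respect to $y^2\in[0,\infty)$ and tends to $1$ at infinity.
\item $u^{(1)}(0,x)=u^{(2)}(0,x)=\abs{x}^{-i}=(\cos\log\abs x,\,-\sin\log\abs x)$.
\item $\abs{u^{(1)}(t,0)}\ne\abs{u^{(2)}(t,0)}$ for every $t>0$.
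\end{enumerate}
Both functions also solve a single complex equation $u_t=(\fa(\abs u)u_x)_x$, where $\fa$ is smooth, $\Re\fa>0$, and $\fa=1$ near $0$ and near $\infty$.
\end{theorem}

\begin{remark}
The nonuniqueness is for the Cauchy problem on the line, with a bounded datum that does not decay at infinity. Restricting to $\abs x<1$ gives blow-up, though not nonuniqueness, for a Dirichlet problem with smooth data. We do not claim that the blow-up in Theorem~\ref{thm3} is stable under perturbations of the datum, and we do not determine the largest $\nu$ for which singularities occur.
\end{remark}

\section{Some Applications of Main Results}\label{sec:app}

\subsection{Gaussian estimates}

\begin{corollary}\label{cor1}
Let $\Omega\subset\bR$ be an open interval containing $0$, and let $A$ be as in Theorem~\ref{thm1}(b). Then $\IH$ and $\LB$ both fail for \eqref{eq:lin} in $\bR\times\Omega$. The Green's matrix, which exists classically for $s<t<0$, does not satisfy \eqref{eq:gauss} for any positive $C$, $\kappa$, and $T$.
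\end{corollary}

\begin{proof}
The solution $u$ is unbounded near the origin, which proves the first assertion. Choose $\chi\in C_c^\infty((-T,T)\times\Omega)$ equal to $1$ near the origin. Since $u$ and $A$ are smooth away from the origin, $f=(\chi u)_t-(A(\chi u)_x)_x$ is bounded. For $t<0$,
\[
(\chi u)(t,x)=\int_{-T}^t\int_\Omega\cG(t,x,s,\xi)f(s,\xi)\,d\xi\,ds .
\]
Hence \eqref{eq:gauss} would make $\chi u$ bounded for $t<0$, which it is not.
\end{proof}

\begin{remark}
Gaussian estimates do hold when $A$ is uniformly close to $\alpha(t,x)I$ for a real elliptic scalar $\alpha$, with a closeness that depends on the ellipticity constant of $\alpha$; see \cite[\S4.2]{CDK}. Since $\theta$ is arbitrary in Theorem~\ref{thm1}, the dependence cannot be removed: no condition of the form $\norm{A-\alpha I}\le\varepsilon\alpha$ with a universal $\varepsilon>0$ implies local boundedness.
\end{remark}

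\subsection{$L^p$ bounds for the solution operators}
Uniform $L^p$ bounds for the solution operators are a basic hypothesis in the theory of the Cauchy problem with rough coefficients \cite{AMP}.

\begin{corollary}
For each $p\in[1,\infty]$ with $p\ne2$, there is a uniformly parabolic equation \eqref{eq:cx} whose solution operators are not uniformly bounded in $L^p(\bR)$, even on a bounded time interval.
\end{corollary}

\begin{proof}
If $p>2$, take $\gamma\in(1/p,1/2)$. The solution $\cG(t,\cdot,-2,0)$ belongs to $L^p$ at $t=-1$, and by Theorem~\ref{thm1}(c) its norm tends to infinity as $t\uparrow0$. The case $p<2$ follows by duality, with the coefficient $\overline{a(-t,x)}$.
\end{proof}

\subsection{Quasilinear systems}

\begin{corollary}
For all $n\ge1$ and $m\ge2$, there are a smooth symmetric $m\times m$ matrix $A(u)$ satisfying \eqref{eq:ell} and a datum $u_0$, bounded together with all its derivatives, such that the problem
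\[
u_t=\sum_{k=1}^nD_k\bigl(A(u)D_ku\bigr)\quad\text{in }(-1,\infty)\times\bR^n,\qquad u(-1,\cdot)=u_0,
\]
has at least two bounded weak solutions, and no bounded weak solution is continuous.
\end{corollary}

\begin{proof}
Regard $u^{(1)}$ and $u^{(2)}$ as functions of $(t,x_1)$, append $m-2$ zero components, and extend $A$ by an identity block. By Lemma~\ref{lem:ws}, every bounded weak solution with the same datum agrees with these for $t<0$. It is therefore discontinuous at the origin.
\end{proof}

An affine change of $u$ places the range of both solutions in any prescribed ball. We may thus take the components to be positive densities, and $\abs u^2$ is an entropy of the system.
With four equations, the solution itself can blow up.

\begin{corollary}
For every $\gamma\in(0,1/2)$ there is a smooth symmetric $4\times4$ matrix $A(u)$ satisfying \eqref{eq:ell} for which \eqref{eq:ql} has a solution that is smooth and bounded at each time $t<0$, and $\sup_x\abs{u(t,x)}\ge c\abs{t}^{-\gamma/2}$ with $c>0$.
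\end{corollary}

\begin{proof}
By Theorem~\ref{thm3}, ii), $y^2$ is a smooth function of $\rho=\abs{U_-(y)}\in(1,\abs{U_-(0)}]$. So the matrix in Theorem~\ref{thm1}(b) can be written as $A_0(y)=B(\rho)$, where $B$ is smooth and equals $I$ near $\rho=1$. Extend $B$ to a smooth symmetric positive definite function that equals $I$ near $0$ and near $\infty$. The pair formed by the solutions in Theorems~\ref{thm3} and~\ref{thm1} solves the block diagonal system with blocks $A(u^{(1)})$ and $B(\abs{u^{(1)}})$.
\end{proof}

\section{Proofs of Main Theorems}\label{sec:p}

\subsection{Self-similar solutions}
Let $\gamma\in\bC\setminus\{0\}$ with $0\le\Re\gamma<1/2$, and put
\[
b=1-\gamma .
\]
Let $\sigma\in\{-1,+1\}$ denote the sign of $t$, and write $y=x/\sqrt{\abs t}$.
The function $\abs{t}^{-\gamma/2}U(y)$ solves \eqref{eq:cx} in $\{\sigma t>0\}$ with the coefficient $a_0(y)$ if and only if
\begin{equation}\label{eq:prof}
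(a_0U')'=-\frac\sigma2\,(yU'+\gamma U).
\end{equation}
This holds for $U=V'$ whenever
\begin{equation}\label{eq:V}
a_0V''=-\frac\sigma2\,(yV'-bV),
\end{equation}
as one sees by differentiating. Where $y>0$ and $V\ne0$, we set
\begin{equation}\label{eq:wZ}
w=\frac{yV'}{V},\qquad Z=\frac{V''}{V}=\frac{yw'+w^2-w}{y^2}.
\end{equation}
If $w$ and $Z$ do not vanish, then
\begin{equation}\label{eq:read}
a_0=-\sigma\,\frac{w-b}{2Z},\qquad \frac{U'}{yU}=\frac Zw .
\end{equation}
The first identity is equivalent to \eqref{eq:V}, and the second follows from $U=V'$. Our plan is to choose the curve $w$ and to use \eqref{eq:read} as the definition of $a_0$.

A solution of \eqref{eq:prof} with $a_0\equiv1$ will be called a \emph{heat profile}. For a heat profile $U$, the function $V=(yU+2\sigma U')/b$ satisfies $V'=U$ and \eqref{eq:V}. We always use this $V$ to define $w$ and $Z$, so that
\begin{equation}\label{eq:wheat}
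\frac bw=1+\frac{2\sigma U'}{yU},\qquad Z=-\frac\sigma2\,(w-b).
\end{equation}
If $\Re\gamma=0$, then a direct computation shows that heat profiles satisfy
\begin{equation}\label{eq:mono}
\Bigl(e^{\sigma y^2/4}\,(\abs U^2)'\Bigr)'=2e^{\sigma y^2/4}\abs{U'}^2 .
\end{equation}
We shall need three heat profiles, whose properties are collected in Lemma~\ref{lem:heat}. For $\sigma=-1$ we use
\[
H(y)=\frac1{\Gamma(1+\gamma)}\int_0^\infty r^\gamma(y+2r)e^{-r^2-ry}\,dr,
\]
and for $\sigma=+1$ we use
\[
P(y)=\frac1{\sqrt{4\pi}}\int_0^\infty r^{-\gamma}e^{-(y+r)^2/4}\,dr,\qquad K(y)=P(y)+P(-y).
\]

By a \emph{cone field} we mean an open set $\cC\subset(\bC\setminus\{0,b\})\times\bC$ such that each fiber $\cC(w)$ is a convex cone, possibly empty, and
\begin{equation}\label{eq:cone}
\sigma\Re\frac{\zeta}{w-b}<0,\qquad\forall\zeta\in\cC(w).
\end{equation}
A continuous, piecewise smooth arc $z(s)$ on a compact interval is \emph{admissible} if its one-sided derivatives belong to $\cC(z(s))$ at every point. This property does not depend on the parametrization.
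The following lemma turns an admissible arc into a profile.

\begin{lemma}\label{lem:glue}
Let $\cC$ be a cone field, and let $U_\infty$ be a heat profile on $(0,\infty)$, with associated functions $V_\infty,w_\infty,Z_\infty$. Suppose that at some $y_1>0$ we have $V_\infty\ne0$ and $Z_\infty\in\cC(w_\infty)$, and that an admissible arc leads from $1$ to $w_\infty(y_1)$.

Then, for every $y_2>y_1$ close enough to $y_1$, there are smooth even functions $U,a_0$ on $\bR$ that solve \eqref{eq:prof} and have the following properties.
\begin{enumerate}[i)]
\item $U=U_\infty$ and $a_0=1$ on a neighborhood of $[y_2,\infty)$.
\item On $[0,y_2]$, $U$ does not vanish and \eqref{eq:read} holds, where $w$ and $Z$ are smooth functions of $y^2$ with $Z\in\cC(w)$.
\end{enumerate}
In particular, $a_0$ takes values in a compact subset of $\{\Re z>0\}$.
\end{lemma}

\begin{proof}
Parametrize the arc by $z:[0,1]\to\bC$. We first construct a continuous, piecewise smooth function $w$ on $[0,y_2]$ for which $Z$, defined by the last expression in \eqref{eq:wZ}, belongs to $\cC(w)$.

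Since $z(0)=1$, the function
\[
q(s)=2z'(s)+z(s)\,\frac{z(s)-1}{s}
\]
is smooth near $s=0$, and $q(0)=3z'(0)\in\cC(1)$. Fix $s_0\in(0,1)$ such that $z$ is smooth and $q\in\cC(z)$ on $[0,s_0]$. For a number $y_0\in(y_1/2,y_1)$ to be chosen, define
\[
w(y)=\begin{cases}
z(s_0y^2/y_0^2),&0\le y\le y_0,\\[2pt]
z\Bigl(s_0+(1-s_0)\dfrac{y-y_0}{y_1-y_0}\Bigr),&y_0\le y\le y_1,\\[6pt]
w_\infty(y),&y_1\le y\le y_2 .
\end{cases}
\]
On the first interval, $Z=s_0y_0^{-2}\,q(s_0y^2/y_0^2)\in\cC(w)$. On the second, $Z$ is a positive multiple of
\[
z'+\frac{y_1-y_0}{(1-s_0)y}\,(z^2-z).
\]
The pairs $(z,z')$ form a compact subset of the open set $\cC$. Hence $Z\in\cC(w)$ there if $y_0$ is close to $y_1$. On the third interval the same is true by continuity, if $y_2$ is close to $y_1$.

Next we remove the finitely many corners, which lie in $(0,y_2)$. Let $y_*$ be one of them, let $w_*=w(y_*)$, and let $p_\pm$ be the one-sided derivatives. The condition $yp+w^2-w\in\cC(w)$ is open in $(y,w,p)$ and convex in $p$. So it holds on a neighborhood $N$ of the compact set $\{y_*\}\times\{w_*\}\times[p_-,p_+]$. Take a cut-off function $\chi$ with small support that equals $1$ near $y_*$, and replace $w$ by $\tilde w=\chi w_\eta+(1-\chi)w$, where $w_\eta$ is a mollification of $w$. We have
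\[
\tilde w'=\chi\,(w')_\eta+(1-\chi)w'+\chi'(w_\eta-w).
\]
The first two terms form an average of nearby values of $w'$, and the last tends to zero uniformly as $\eta\to0$. Thus $(y,\tilde w,\tilde w')\in N$ on the support of $\chi$, if this support is small and then $\eta$ is small. We may therefore assume that $w$ is smooth, with $w$ unchanged near $0$ and near $y_2$.

Now define
\[
V(y)=V_\infty(y_2)\exp\Bigl(\int_{y_2}^yw(r)\,\frac{dr}r\Bigr),\qquad 0<y\le y_2,
\]
and $V=V_\infty$ for $y\geq y_2$. The two definitions agree near $y_2$. Near $0$, the function $(w-1)/y^2$ is smooth in $y^2$, and so $V/y$ is a smooth nonvanishing function of $y^2$. Hence $U=V'=wV/y$ is a smooth nonvanishing function of $y^2$ on $[0,y_2]$. By \eqref{eq:cone}, $Z$ does not vanish there, and the first formula in \eqref{eq:read} defines a smooth function $a_0$ of $y^2$ with positive real part. It equals $1$ near $y_2$, and we put $a_0=1$ for $y\ge y_2$. Then \eqref{eq:V} holds for $y>0$, and the even extensions of $U$ and $a_0$ solve \eqref{eq:prof}.
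\end{proof}

\subsection{Proof of Theorem~\ref{thm1}}
We take $\sigma=-1$ and use the cone field
\[
\cC(w)=\Bigl\{\zeta\ne0:\ \Bigl\lvert\arg\frac\zeta{w-b}\Bigr\rvert<\theta\Bigr\}.
\]
The hypothesis on $\gamma$ says that $\gamma e^{\pi\cot\theta}<b$. Choose $\kappa>\cot\theta$ with $\gamma e^{\pi\kappa}<b$, and consider the half turn
\[
z(s)=b+\gamma e^{(\kappa+i)s},\qquad 0\le s\le\pi .
\]
It avoids $0$ and $b$, and it is admissible because $z'/(z-b)=\kappa+i$. It leads from $1$ to the point $b-\gamma e^{\pi\kappa}\in(0,b)$.

Let $U_\infty=H$. By Lemma~\ref{lem:heat}, $H>0$ and $H'<0$ on $[0,\infty)$, and $H'/(yH)\to0$ as $y\to\infty$. By \eqref{eq:wheat}, $w_\infty$ is a continuous map from $(0,\infty)$ to $(0,b)$ that tends to $0$ as $y\to0$ and to $b$ as $y\to\infty$. Hence $w_\infty(y_1)=z(\pi)$ for some $y_1>0$. Moreover, $Z_\infty=(w_\infty-b)/2\in\cC(w_\infty)$.

Lemma~\ref{lem:glue} now gives $U$ and $a_0$. They vanish nowhere, and $\abs{\arg a_0}<\theta$ by \eqref{eq:read}. Part (a) follows from Lemma~\ref{lem:join}, applied with $U_-=U$ and $U_+=K$.

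By \eqref{eq:read}, $U'/y=UZ/w$ is smooth, even, and nonvanishing on $[-y_2,y_2]$. Let $e(y)$ be the unit vector in its direction. Put $A_0=S(a_0,e)$ on $[-y_2,y_2]$ and $A_0=I$ elsewhere. Since $\gamma$ is real, $u_x$ is a real multiple of $e(y)$ when $t<0$ and $\abs y\le y_2$. So part (b) follows from \eqref{eq:S}.

For part (c), we write down a solution of the transposed equation. Let
\[
E(y)=\exp\Bigl(-\int_0^y\frac{r\,dr}{2a_0(r)}\Bigr),\qquad\Phi=EU,\qquad
\varphi(t,x)=\abs{t}^{(\gamma-1)/2}\,\Phi\Bigl(\frac x{\sqrt{\abs t}}\Bigr),\quad t<0 .
\]
The function $\Phi$ has no zeros, and it decays like a Gaussian together with its derivatives. We have $a_0\Phi'+\frac12y\Phi=Ea_0U'$, and therefore by \eqref{eq:prof},
\[
\bigl(a_0\Phi'+\tfrac12y\Phi\bigr)'=E\bigl((a_0U')'-\tfrac12yU'\bigr)=\tfrac12\gamma\Phi .
\]
This says that $\varphi_t+(a\varphi_x)_x=0$. Consequently, for every finite energy solution $v$ of \eqref{eq:cx} on an interval of negative times,
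\begin{equation}\label{eq:cons}
\int_\bR v(t,x)\varphi(t,x)\,dx\quad\text{is independent of }t.
\end{equation}
By scaling, with $p'$ the conjugate exponent of $p$,
\begin{equation}\label{eq:phinorm}
\norm{\varphi(t,\cdot)}_{L^{p'}}=\abs{t}^{(\gamma-1/p)/2}\norm{\Phi}_{L^{p'}} .
\end{equation}
For $v=\cG(\cdot,\cdot,s,\xi)$, the integral in \eqref{eq:cons} equals $\varphi(s,\xi)\neq0$, as we see by letting $t\downarrow s$. H\"older's inequality and \eqref{eq:phinorm} give part (c). \qed

\subsection{Proof of Theorem~\ref{thm2}}
Denote the solution by $u_a$. The energy inequality gives
\[
\sup_{t>0}\,\norm{u_{\tilde a}(t,\cdot)-u_a(t,\cdot)}_{L^2}\le C\norm{(\tilde a-a)\,\partial_xu_a}_{L^2((0,\infty)\times\bR)},
\]
and the right side tends to zero as $\tilde a\to a$ in $\cX$, by dominated convergence. So for each open rectangle $I\times J\subset(0,\infty)\times\bR$ and each $N$, the set
\[
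\mathcal F=\{a\in\cX:\ \abs{u_a}\le N\text{ a.e. in }I\times J\}
\]
is closed. Countably many such sets suffice, so by Baire's theorem we need only show that $\mathcal F$ has empty interior.

Let $a\in\cX$. The energy inequality with bounded approximations of the weight $e^{\abs x}$ shows that $e^{\abs x}u_a$ and $e^{\abs x}\partial_xu_a$ are square integrable on bounded time intervals. Testing the equation with cut-off functions then gives $\int u_a(t,x)\,dx=\int g$. In particular, $u_a(t,\cdot)\ne0$ for all $t$.

Fix $T\in I$ and a small $\eta>0$. For $x_0\in J$, define
\[
\tilde a(t,x)=\begin{cases}
1,&T-2\eta\le t<T-\eta,\\
a_0\bigl((x-x_0)/\sqrt{T-t}\,\bigr),&T-\eta\le t<T,\\
a(t,x),&\text{otherwise}.
\end{cases}
\]
Then $\tilde a\in\cX$ and $d(a,\tilde a)\le C\eta$. The function $h=u_{\tilde a}(T-\eta,\cdot)$ does not depend on $x_0$. It is the heat evolution for time $\eta$ of the nonzero $L^2$ function $u_a(T-2\eta,\cdot)$. Put
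\[
\Lambda(x_0)=\int_\bR h(x)\,\varphi(-\eta,x-x_0)\,dx .
\]
The Fourier transform of $\Lambda$ is $\hat h$ times the Fourier transform of the even function $\varphi(-\eta,\cdot)$. The first factor is a nonzero $L^2$ function times a Gaussian. The second is bounded on $\bR$, entire, and not identically zero. Hence $\Lambda$ is real analytic and not identically zero, and we can choose $x_0\in J$ with $\Lambda(x_0)\ne0$.

Suppose that $\tilde a\in\mathcal F$, and let $r>0$ satisfy $(x_0-r,x_0+r)\subset J$. By \eqref{eq:cons}, for almost every $t<T$ close to $T$,
\[
\abs{\Lambda(x_0)}\le N\norm{\varphi(t-T,\cdot)}_{L^1}+\norm{g}_{L^2}\norm{\varphi(t-T,\cdot)}_{L^2(\abs x>r)} .
\]
As $t\uparrow T$, the first term tends to zero by \eqref{eq:phinorm} with $p=\infty$, and the second by the Gaussian decay of $\Phi$. This is a contradiction. Thus $\tilde a\notin\mathcal F$, and $\eta$ is arbitrarily small. \qed

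\subsection{Proof of Theorem~\ref{thm3}}
Throughout this proof,
\[
\gamma=i,\qquad b=1-i .
\]
A self-similar solution then has modulus $\abs{U(y)}$. To express the coefficient as a function of the solution, we make this modulus strictly monotone. For this we use the cone fields
\[
\cC_\sigma(w)=\Bigl\{\zeta:\ \sigma\Re\frac\zeta{w-b}<0,\quad\sigma\Re\frac\zeta w>0\Bigr\}.
\]
By \eqref{eq:read}, the inclusion $Z\in\cC_\sigma(w)$ means that $\Re a_0>0$ and $\sigma\abs U'/y>0$. An arc is admissible for $\cC_{-1}$ exactly when $\abs{z-b}$ has positive and $\abs z$ has negative one-sided derivatives.

\medskip
\noindent\emph{Step 1. The solution before the singular time.}
Let $\sigma=-1$. By Lemma~\ref{lem:heat}, $e^{-y^2/4}(\abs H^2)'\to0$ as $y\to\infty$, and $H$ is not constant on any half-line. Integrating \eqref{eq:mono} from $y$ to $\infty$, we find that $(\abs H^2)'<0$ on $[0,\infty)$. Since $\abs H\to1$ at infinity, also $\abs H>1$. Thus for $U_\infty=H$, \eqref{eq:wheat} gives
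\begin{equation}\label{eq:far}
\Re\frac b{w_\infty(y)}=1-\frac{2\abs H'}{y\abs H}\longrightarrow+\infty\quad\text{as }y\to0 .
\end{equation}
The left side exceeds $1$ for all $y>0$. So $V_\infty\neq0$, $w_\infty\notin\{0,b\}$, and $Z_\infty\in\cC_{-1}(w_\infty)$ for all $y>0$.

We join $1$ to $w_\infty(y_1)$ in two pieces. The first is
\[
z(s)=b+ie^{(1/4+i)s},\qquad0\le s\le\pi/4 .
\]
It starts at $1$ and ends at $pb$, where $p=1-e^{\pi/16}/\sqrt2\in(0,1)$. The distance $r=\abs{z-b}=e^{s/4}$ has a positive derivative. Furthermore, $\abs z^2=2+r^2-2\sqrt2\,r\cos(\pi/4-s)$, so
\[
\frac12\frac d{ds}\abs z^2=\frac r4\Bigl(r-\sqrt2\cos\Bigl(\frac\pi4-s\Bigr)\Bigr)-\sqrt2\,r\sin\Bigl(\frac\pi4-s\Bigr).
\]
The convex function $r$ and the concave function $\sqrt2\cos(\pi/4-s)$ agree at $s=0$, and the former is smaller at $s=\pi/4$. Hence the first term is negative for $s>0$ and zero for $s=0$. The second term is negative for $s<\pi/4$ and zero for $s=\pi/4$. This piece is therefore admissible.

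By \eqref{eq:far}, we can choose $y_1>0$ such that $\xi_1=w_\infty(y_1)/b$ satisfies $\Re(1/\xi_1)>1/p$. Equivalently, $\abs{\xi_1}^2<p\Re\xi_1$, and in particular $\abs{\xi_1}<p$. The second piece is the segment $b\,\xi(s)$, where $\xi(s)=p+s(\xi_1-p)$ and $0\le s\le1$. The functions $\abs\xi^2$ and $\abs{\xi-1}^2$ are convex in $s$, and
\[
\frac d{ds}\abs\xi^2\Big|_{s=1}=2\bigl(\abs{\xi_1}^2-p\Re\xi_1\bigr)<0,\qquad
\frac d{ds}\abs{\xi-1}^2\Big|_{s=0}=2(1-p)(p-\Re\xi_1)>0 .
\]
So this piece is admissible as well.

Lemma~\ref{lem:glue} yields a profile $U_-$, a coefficient $a_-$, and a number $y_->0$, such that $U_-=H$ and $a_-=1$ near $[y_-,\infty)$. The modulus $\abs{U_-}$ has a negative derivative with respect to $y^2$ on $[0,\infty)$ and tends to $1$ at infinity.

\medskip
\noindent\emph{Step 2. The first continuation.}
From now on let $\sigma=+1$. The first continuation is the heat flow of $\abs x^{-i}$, whose profile is $K$. Since $K'(0)=0$, \eqref{eq:mono} shows that $\abs K$ is nondecreasing on $[0,\infty)$. Hence
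\begin{equation}\label{eq:Krange}
0<\abs{K(0)}\le\abs K\le1,
\end{equation}
where $K(0)=2P(0)\neq0$ by Lemma~\ref{lem:heat}.

\medskip
\noindent\emph{Step 3. The second continuation.}
We perturb $K$ so that its modulus drops below $\abs{K(0)}$ near $y=0$, where we are still free to choose the coefficient. By Lemma~\ref{lem:heat},
\[
\lambda:=-\frac{P'(0)}{P(0)}=\frac{\Gamma(1-i/2)}{\Gamma((1-i)/2)},\qquad\text{so that}\qquad
\frac b\lambda=\frac{2\,\Gamma(3/2-i/2)}{\Gamma(1-i/2)} .
\]
An argument of $b/\lambda$ is therefore
\[
\alpha=\int_1^{3/2}\Im\frac{\Gamma'}\Gamma\Bigl(r-\frac i2\Bigr)\,dr
=-\int_1^{3/2}\sum_{k=0}^\infty\frac{1/2}{(r+k)^2+1/4}\,dr .
\]
The sum lies between $0$ and $\pi^2/12$, so $-\pi/4<\alpha<0$. Fix $\eta\in(0,\abs\alpha)$, and let $\delta$ be a small complex number with $\arg\delta=\alpha-\pi/2+\eta$. Then
\[
\arg\frac{\delta\lambda}b=-\frac\pi2+\eta,\qquad \arg(\delta\lambda)=-\frac{3\pi}4+\eta .
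\]
Since $\cC_{+1}(1)$ is the open quadrant $\{\Re\zeta>0,\ \Im\zeta<0\}$, we have
\begin{equation}\label{eq:delta}
\Re\delta<0,\qquad\Re(\delta\lambda)<0,\qquad\delta\lambda/b\in\cC_{+1}(1).
\end{equation}
The direction of $\delta$ stays fixed as $\abs\delta\to0$.

Consider the heat profile $U_\infty=K+2\delta P$. Recall that $K$ is even, $K(0)=2P(0)$, and $K''(0)=-\frac i2K(0)$ by \eqref{eq:prof}. Taylor's formula gives, for small $y>0$ and $\delta$,
\[
\frac{U_\infty(y)}{K(0)}=1+\delta+O(\abs\delta y+y^2),\qquad
\frac{U_\infty'(y)}{U_\infty(y)}=-\delta\lambda-\frac i2\,y+O(\abs\delta^2+\abs\delta y+y^3).
\]
Take $y_1=\abs\delta^{2/3}$. For $\abs\delta$ small, the first two inequalities in \eqref{eq:delta} give
\begin{align}
\frac{\abs{U_\infty(y_1)}}{\abs{K(0)}}&=1+\Re\delta+O(\abs\delta^{4/3})<1,\label{eq:low}\\
\Re\frac{U_\infty'(y_1)}{U_\infty(y_1)}&=-\Re(\delta\lambda)+O(\abs\delta^{5/3})>0 .\label{eq:inc}
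\end{align}
By \eqref{eq:wheat}, $b/w_\infty(y_1)=b-2\delta\lambda/y_1+O(\abs\delta)$, and hence
\[
w_\infty(y_1)=1+\frac{2\delta\lambda}{by_1}+O(\abs\delta^{2/3}).
\]
The middle term has size comparable to $\abs\delta^{1/3}$. Thus the segment from $1$ to $w_\infty(y_1)$ shrinks to a point as $\delta\to0$, and its direction converges to that of $\delta\lambda/b$. By \eqref{eq:delta} and the openness of $\cC_{+1}$, this segment is admissible when $\abs\delta$ is small. We fix such a $\delta$. By \eqref{eq:wheat} and \eqref{eq:inc}, $Z_\infty\in\cC_{+1}(w_\infty)$ at $y_1$.

Lemma~\ref{lem:glue} yields a profile $U_+$, a coefficient $a_+$, and a number $y_+>y_1$, such that $U_+=K+2\delta P$ and $a_+=1$ near $[y_+,\infty)$. In view of \eqref{eq:low}, we take $y_+$ so close to $y_1$ that
\begin{equation}\label{eq:gap}
\abs{U_+(y_+)}<\abs{K(0)} .
\end{equation}
On $[0,y_+]$, the modulus $\abs{U_+}$ has a positive derivative with respect to $y^2$. By \eqref{eq:mono} it keeps increasing on $[y_+,\infty)$, and its limit is $1$.

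\medskip
\noindent\emph{Step 4. The coefficient as a function of the solution.}
Consider the intervals
\[
I_+=\bigl[\,\abs{U_+(0)},\abs{U_+(y_+)}\,\bigr],\qquad I_-=\bigl[\,\abs{U_-(y_-)},\abs{U_-(0)}\,\bigr].
\]
By \eqref{eq:gap} and Step~1, $I_+\subset(0,\abs{K(0)})$ and $I_-\subset(1,\infty)$. The map $y^2\mapsto\rho=\abs{U_\pm(y)}$ is a diffeomorphism of $[0,y_\pm^2]$ onto $I_\pm$. On $I_\pm$ we define
\[
\fa(\rho)=a_\pm(y),\qquad \fe(\rho)=\text{the unit vector in the direction of }\frac{U_\pm'(y)}{y\,U_\pm(y)} .
\]
Both are smooth up to the endpoints, by Lemma~\ref{lem:glue}, ii). Between the two intervals we set $\fa=1$. The result is smooth because $a_\pm=1$ near $y_\pm$. Extend $\fa$ to a smooth function on $[0,\infty)$ with positive real part that equals $1$ near $0$ and near $\infty$. Extend $\fe$ to a smooth function from $(0,\infty)$ to the unit circle.

The values of $\abs{U_\pm}$ on $[y_\pm,\infty)$ lie in the closed gap between $I_+$ and $I_-$. By \eqref{eq:Krange}, so do all values of $\abs K$. Consequently,
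\begin{equation}\label{eq:match}
\fa(\abs{U_-})=a_-,\qquad\fa(\abs{U_+})=a_+,\qquad\fa(\abs K)=1\qquad\text{on }\bR .
\end{equation}

Let $u^{(1)}$ and $u^{(2)}$ be the weak solutions that Lemma~\ref{lem:join} associates with the pairs $(U_-,K)$ and $(U_-,U_+)$. They are bounded and smooth except at the origin, and by \eqref{eq:match} they solve $u_t=(\fa(\abs u)u_x)_x$. Properties i)--iii) hold by construction and Lemma~\ref{lem:heat}. Property iv) holds because, for $t>0$,
\[
\abs{u^{(2)}(t,0)}=\abs{U_+(0)}<\abs{K(0)}=\abs{u^{(1)}(t,0)} .
\]

Finally, define
\[
A(u)=S\Bigl(\fa(\abs u),\ \fe(\abs u)\,\frac u{\abs u}\Bigr),\qquad A(0)=I .
\]
This matrix is smooth, symmetric, and positive definite, and it equals $I$ near $0$ and outside a compact set. Let $u$ be one of our two solutions. At a point where $\fa(\abs u)\ne1$, we have $\abs u\in I_\pm$ and
\[
u_x=\frac y{\sqrt{\abs t}}\;\frac{U_\pm'(y)}{y\,U_\pm(y)}\;u,
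\]
which is a real multiple of $\fe(\abs u)u$. By \eqref{eq:S}, $A(u)u_x=\fa(\abs u)u_x$ at such points, and the same is trivially true where $\fa(\abs u)=1$. Hence both functions solve \eqref{eq:ql}. \qed

\section{Appendix}

In the first two lemmas, $\gamma\ne0$ and $0\le\Re\gamma<1/2$.

\begin{lemma}\label{lem:heat}
The function $H$ is a heat profile for $\sigma=-1$, and $P$ and $K$ are heat profiles for $\sigma=+1$. They have the following properties.
\begin{enumerate}[i)]
\item The functions $\abs t^{-\gamma/2}H(x/\sqrt{\abs t})$, $t<0$, and $t^{-\gamma/2}K(x/\sqrt t)$, $t>0$, are smooth up to $t=0$ for $x>0$, with the value $x^{-\gamma}$ there.
\item As $y\to+\infty$, $y^\gamma H$ and $y^\gamma K$ tend to $1$, and the $k$-th derivatives of $H$ and $K$ are $O(y^{-\Re\gamma-k})$. The function $P$ and its derivatives decay like Gaussians.
\item If $\gamma$ is real, then $H>0$ and $H'<0$ on $[0,\infty)$.
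\item $\sqrt{4\pi}\,P(0)=2^{-\gamma}\Gamma\bigl(\frac{1-\gamma}2\bigr)$ and $\sqrt{4\pi}\,P'(0)=-2^{-\gamma}\Gamma\bigl(1-\frac\gamma2\bigr)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A change of variables gives, for $t<0$ and $x>0$,
\[
h(t,x):=\abs t^{-\gamma/2}H\Bigl(\frac x{\sqrt{\abs t}}\Bigr)=-\frac1{\Gamma(1+\gamma)}\int_0^\infty r^\gamma\,\partial_r\bigl(e^{tr^2-rx}\bigr)\,dr .
\]
The integrand solves the heat equation in $(t,x)$. The integral is smooth on $\{t\le0,\ x>0\}$, and $h(0,x)=x^{-\gamma}$.
The functions $t^{-\gamma/2}P(x/\sqrt t)$ and $k(t,x)=t^{-\gamma/2}K(x/\sqrt t)$ are the heat evolutions of $\abs x^{-\gamma}\mathbf 1_{\{x<0\}}$ and $\abs x^{-\gamma}$. This proves the first sentence and i).

The assertions about $H$ and $K$ in ii) follow from $H(y)=y^{-\gamma}h(-y^{-2},1)$ and $K(y)=y^{-\gamma}k(y^{-2},1)$. The decay of $P$ is clear from its definition. An integration by parts gives
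\[
H'(y)=-\frac\gamma{\Gamma(1+\gamma)}\int_0^\infty r^\gamma e^{-r^2-ry}\,dr,
\]
and iii) follows. The substitution $r=2\sqrt s$ gives iv).
\end{proof}

\begin{lemma}\label{lem:join}
Let $U_\pm$ and $a_\pm$ be smooth even functions that solve \eqref{eq:prof} with $\sigma=\pm1$. Suppose that for large $y$ we have $a_\pm=1$, $U_-=H$, and $U_+=K+cP$, where $c\in\bC$. Define
\[
u(t,x)=\abs t^{-\gamma/2}U_\pm\bigl(x/\sqrt{\abs t}\,\bigr),\qquad a(t,x)=a_\pm\bigl(x/\sqrt{\abs t}\,\bigr),\qquad\pm t>0,
\]
and $u(0,x)=\abs x^{-\gamma}$, $a(0,x)=1$. Then $u$ is smooth except at the origin and is a weak solution of \eqref{eq:cx} in $\bR\times\bR$.
\end{lemma}

\begin{proof}
Near a point $(0,x_0)$ with $x_0\ne0$, we have $a=1$. By Lemma~\ref{lem:heat}, $u$ is continuous there and solves the heat equation on both sides of $t=0$. It is therefore a distributional solution of the heat equation near this point, and hence smooth.

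With $R=\abs x+\sqrt{\abs t}$, Lemma~\ref{lem:heat}, ii) gives
\[
\abs u\le CR^{-\Re\gamma},\qquad\abs{u_x}\le CR^{-\Re\gamma-1}.
\]
Since $\Re\gamma<1/2$, it follows that $u_x$ is locally square integrable and, by dominated convergence, that $u$ is continuous in $t$ with values in $L^2_{loc}$. To verify the equation across the origin, multiply a test function by a cut-off function that vanishes for $R\le r$ and equals $1$ for $R\ge2r$, with derivatives of size $r^{-1}$ in $x$ and $r^{-2}$ in $t$. The resulting errors are $O(r^{1-\Re\gamma})$, and they vanish as $r\to0$.
\end{proof}

\begin{lemma}\label{lem:ws}
Let $A$ be Lipschitz and satisfy \eqref{eq:ell}. Let $u$ and $\tilde u$ be bounded weak solutions of $u_t=\sum_kD_k(A(u)D_ku)$ in $(t_0,t_1)\times\bR^n$ that take the same initial value in $L^2_{loc}$. If $Du$ is bounded, then $\tilde u=u$.
\end{lemma}

\begin{proof}
The difference $v=\tilde u-u$ satisfies
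\[
v_t=\sum_kD_k\bigl(A(\tilde u)D_kv+(A(\tilde u)-A(u))D_ku\bigr),
\]
and $\abs{(A(\tilde u)-A(u))D_ku}\le C\abs v$. Test this equation with $\chi^2v$, where $\chi=(e^{-\abs x}-e^{-R})_+$. Absorb the terms containing $Dv$, and let $R\to\infty$. We obtain
\[
\int_{\bR^n}e^{-2\abs x}\abs{v(t,x)}^2\,dx\le C\int_{t_0}^t\int_{\bR^n}e^{-2\abs x}\abs{v}^2\,dx\,ds,
\]
and Gronwall's inequality gives $v=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Amann}
Amann, H.
\textit{Dynamic theory of quasilinear parabolic systems. III. Global existence}.
Math. Z. \textbf{202} (1989), 219--250.

\bibitem{AIC}
Angenent, S.; Ilmanen, T.; Chopp, D. L.
\textit{A computed example of nonuniqueness of mean curvature flow in $\bR^3$}.
Comm. Partial Differential Equations \textbf{20} (1995), 1937--1958.

\bibitem{Aronson}
Aronson, D. G.
\textit{Bounds for the fundamental solution of a parabolic equation}.
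Bull. Amer. Math. Soc. \textbf{73} (1967), 890--896.

\bibitem{Auscher}
Auscher, P.
\textit{Regularity theorems and heat kernel for elliptic operators}.
J. London Math. Soc. (2) \textbf{54} (1996), 284--296.

\bibitem{AMcT}
Auscher, P.; McIntosh, A.; Tchamitchian, Ph.
\textit{Heat kernels of second order complex elliptic operators and applications}.
J. Funct. Anal. \textbf{152} (1998), 22--73.

\bibitem{AMP}
Auscher, P.; Monniaux, S.; Portal, P.
\textit{On existence and uniqueness for non-autonomous parabolic Cauchy problems with rough coefficients}.
Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{19} (2019), 387--471.

\bibitem{CDK08}
Cho, S.; Dong, H.; Kim, S.
\textit{On the Green's matrices of strongly parabolic systems of second order}.
Indiana Univ. Math. J. \textbf{57} (2008), 1633--1677.

\bibitem{CDK}
Cho, S.; Dong, H.; Kim, S.
\textit{Global estimates for Green's matrix of second order parabolic systems with application to elliptic systems in two dimensional domains}.
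Potential Anal. \textbf{36} (2012), 339--372.

\bibitem{DG57}
De Giorgi, E.
\textit{Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari}.
Mem. Accad. Sci. Torino Cl. Sci. Fis. Mat. Nat. (3) \textbf{3} (1957), 25--43.

\bibitem{DG68}
De Giorgi, E.
\textit{Un esempio di estremali discontinue per un problema variazionale di tipo ellittico}.
Boll. Un. Mat. Ital. (4) \textbf{1} (1968), 135--137.

\bibitem{Eidelman}
Eidel'man, S. D.
\textit{Parabolic systems}.
North-Holland, Amsterdam, 1969.

\bibitem{Frehse}
Frehse, J.
\textit{An irregular complex valued solution to a scalar uniformly elliptic equation}.
Calc. Var. Partial Differential Equations \textbf{33} (2008), 263--266.

\bibitem{FM}
Frehse, J.; Meinel, J.
\textit{An irregular complex-valued solution to a scalar linear parabolic equation}.
Int. Math. Res. Not. IMRN (2008), Art. ID rnn074.

\bibitem{GGM}
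Germain, P.; Ghoul, T.-E.; Miura, H.
\textit{On uniqueness for the harmonic map heat flow in supercritical dimensions}.
Comm. Pure Appl. Math. \textbf{70} (2017), 2247--2299.

\bibitem{GKY}
Guo, B.; Kim, S.; Yan, B.
\textit{Irregular diffusions and loss of regularity in polyconvex gradient flows}.
arXiv:2601.01035.

\bibitem{HK}
Hofmann, S.; Kim, S.
\textit{Gaussian estimates for fundamental solutions to certain parabolic systems}.
Publ. Mat. \textbf{48} (2004), 481--496.

\bibitem{JS}
Jia, H.; \v Sver\'ak, V.
\textit{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}
J. Funct. Anal. \textbf{268} (2015), 3734--3766.

\bibitem{Jungel}
J\"ungel, A.
\textit{Entropy methods for diffusive partial differential equations}.
Springer, Cham, 2016.

\bibitem{Kim}
Kim, S.
\textit{Gaussian estimates for fundamental solutions of second order parabolic systems with time-independent coefficients}.
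Trans. Amer. Math. Soc. \textbf{360} (2008), 6031--6043.

\bibitem{LSU}
Lady\v zenskaja, O. A.; Solonnikov, V. A.; Ural'ceva, N. N.
\textit{Linear and quasilinear equations of parabolic type}.
American Mathematical Society, Providence, RI, 1967.

\bibitem{Mooney17}
Mooney, C.
\textit{Finite time blowup for parabolic systems in two dimensions}.
Arch. Ration. Mech. Anal. \textbf{223} (2017), 1039--1055.

\bibitem{Mooney21}
Mooney, C.
\textit{Singularities of complex-valued solutions to linear parabolic equations}.
Int. Math. Res. Not. IMRN (2021).

\bibitem{MRS}
M\"uller, S.; Rieger, M. O.; \v Sver\'ak, V.
\textit{Parabolic systems with nowhere smooth solutions}.
Arch. Ration. Mech. Anal. \textbf{177} (2005), 1--20.

\bibitem{Nash}
Nash, J.
\textit{Continuity of solutions of parabolic and elliptic equations}.
Amer. J. Math. \textbf{80} (1958), 931--954.

\bibitem{Soucek}
Sou\v cek, J.
\textit{Singular solutions to linear elliptic systems}.
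Comment. Math. Univ. Carolin. \textbf{25} (1984), 273--281.

\bibitem{SJ}
Star\'a, J.; John, O.
\textit{Some (new) counterexamples of parabolic systems}.
Comment. Math. Univ. Carolin. \textbf{36} (1995), 503--510.

\bibitem{SJM}
Star\'a, J.; John, O.; Mal\'y, J.
\textit{Counterexample to the regularity of weak solution of the quasilinear parabolic system}.
Comment. Math. Univ. Carolin. \textbf{27} (1986), 123--136.

\end{thebibliography}
\end{document}
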